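\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\title{\bf\boldmath General $\tau$-functions for the elliptic difference Painlev\'e equation of type $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ipr}[2]{(#1|#2)}
\newcommand{\hf}{\tfrac12}
\newcommand{\vt}{\vartheta}
\newcommand{\vep}{\varepsilon}
\newcommand{\cyc}{\sum_{\rm cyc}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\maketitle

\begin{abstract}
We solve the bilinear form of the elliptic Painlev\'e equation without the balancing condition required by hypergeometric $\tau$-functions. The solution has two free constants and is an explicit $W(E_8)$-invariant series of theta functions, convergent under a Diophantine condition. A Fredholm determinant obtained by resumming this series gives meromorphic solutions for every elliptic curve and every nonzero step, on the complement of a discrete family of parallel hyperplanes.
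\end{abstract}

\section*{Introduction}

The elliptic Painlev\'e equation heads Sakai's list of discrete Painlev\'e equations \cite{Sakai}. Ohta, Ramani and Grammaticos \cite{ORG} wrote it as a bilinear system on the $E_8$ lattice $P$, and Kajiwara et al.\ \cite{KMNOY03,KMNOY06} identified the two descriptions. In Noumi's formulation \cite{Noumi}, the unknown is a function $\tau(x)$ on a subset of $V=\bC^8$ stable under translation by $P\delta$. It is called an {\em ORG $\tau$-function} if it satisfies 7560 Hirota equations, recalled in Section \ref{sec:1}.

The main result of \cite{Noumi} (Theorems 6.1--6.3) is an explicit $W(E_7)$-invariant solution, given by Casorati determinants or by the multiple integrals of Rains \cite{Rains05}. It has no free constant, and it lives only on the hyperplanes $\hf(x_0+\cdots+x_7)\in\varpi+\bZ\delta$, where $\varpi$ is a period. The lens versions in \cite{KY,CGS} are also of hypergeometric type.

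For generic parameters one expects a Fourier series of the kind found by Gamayun, Iorgov and Lisovyy \cite{GIL} for Painlev\'e VI, and in \cite{BS,JNS} for $q$-Painlev\'e equations. In the elliptic case its coefficients should be partition functions of the E-string theory. The closest work is that of Kim and Wang \cite{KW}, who derive the corresponding bilinear relations by a bootstrap argument and test them against instanton expansions. We know of no proof to all orders, and of no convergence result.

\medskip
In this paper we construct such a solution. It has the form
\[
\tau(x)=\sum_{k=0}^{\infty}\Lambda^k\,Z_k(x)\,
\big[\tfrac{1}{2\delta}\ipr{x}{x}+c-k\delta\big],
\]
where $[z]$ is the odd theta function, $\Lambda$ and $c$ are free, and $Z_k$ is a finite sum of products of theta functions indexed by quadruples of strict partitions. We prove that every $Z_k$ is $W(E_8)$-invariant and that $\tau$ satisfies all the Hirota equations (Theorem \ref{thm:formal}). For Diophantine $\delta$ the series converges on a tube domain in $V$ (Theorem \ref{thm:conv}). We then resum it as a Fredholm determinant, which needs no condition on $\delta\neq0$ or on the size of $\Lambda\ne0$. This gives meromorphic ORG $\tau$-functions on the complement of a discrete family of parallel hyperplanes (Theorem \ref{thm:det}). The two constants are independent modulo gauge transformations, apart from a possible countable set of moduli in the case of the determinant (Proposition \ref{prop:rank}). In this sense we obtain the general solution. We do not show that every solution is of this form; Section \ref{sec:8} lists what remains open.

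Several ingredients have precedents. The shape of $Z_k$ is suggested by the $O(k)$ formula for the elliptic genus of $k$ E-strings \cite{KKLPV}. Nawata and Zhu \cite{NZ} conjectured sums over Young diagrams for its five-dimensional analogue. The residue arguments of Section \ref{sec:3} adapt the usual treatment of soliton $\tau$-functions \cite{JM}, and the function $B(z)$ used there is modelled on the coefficients of van Diejen's operator \cite{vD}. Fredholm determinants for Painlev\'e VI and $q$-Painlev\'e VI are given in \cite{GL,DR}. Proving identities between elliptic integrals through their expansions in the nome is a method of Rains \cite{Rains18}. The proof of one combinatorial lemma is deferred to Appendix \ref{sec:A}.

\section{The ORG system and theta functions}\label{sec:1}

Let $v_0,\ldots,v_7$ be the orthonormal basis of $V=\bC^8$ with respect to a symmetric bilinear form $\ipr{\cdot}{\cdot}$, and put $x_i=\ipr{v_i}{x}$. The $E_8$ lattice is
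\[
P=P_0\cup(\phi+P_0),\qquad \phi=\hf(v_0+\cdots+v_7),
\]
where $P_0\subset\bZ^8$ is the $D_8$ lattice of vectors with even coordinate sum. A {\em $C_3$-frame} is a set $\{\pm a_0,\pm a_1,\pm a_2\}$ with $\ipr{a_i}{a_j}=\delta_{ij}$ and $a_i\pm a_j\in P$ for all $i,j$. The group $W(E_8)$ acts transitively on the $C_3$-frames \cite[Proposition 1.4]{Noumi}.

Put $e(z)=e^{2\pi\sqrt{-1}z}$, $\Omega=\bZ+\bZ\varpi$ with $\Im\varpi>0$, $p=e(\varpi)$ and $q=e(\delta)$. Fractional powers of $p$ and $q$ are defined through $\varpi$ and $\delta$. We write
\[
(u;p)=\prod_{i\ge0}(1-p^iu),\qquad (u;p,q)=\prod_{i,j\ge0}(1-p^iq^ju),
\]
\[
\theta(u)=(u;p)(p/u;p),\qquad [z]=e(-z/2)\,\theta(e(z)).
\]
A double sign inside a function stands for the product of the two values. The function $[z]$ is odd, and
\[
[z+\nu]=\pm e\big(\eta_\nu(z+\tfrac\nu2)\big)[z]\quad(\nu\in\Omega),\qquad \eta_{m+n\varpi}=-n .
\]
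The Hirota equation attached to a $C_3$-frame is
\begin{equation}\label{eq:H}
\cyc[\ipr{a_1\pm a_2}{x}]\,\tau(x\pm a_0\delta)=0,
\end{equation}
where the sum runs over the cyclic permutations of $(a_0,a_1,a_2)$.

This normalization covers the whole elliptic case of \cite{Noumi}. Indeed, multiplying $[z]$ by $e(c_0z^2)$ is compensated by multiplying $\tau$ by $e(c_0\ipr xx^2/4\delta^2)$. Moreover, for any period lattice and any $\delta\ne0$, a choice of basis and a rescaling of $x$ and $\delta$ give $\Omega=\bZ+\bZ\varpi$ with $\Im\delta>0$.

We use two classical facts. First, the entire functions with the same multipliers as $[z]^2$ form a two-dimensional space, spanned by the functions $[z\pm\alpha]$. Each such function $F$ satisfies
\begin{equation}\label{eq:three}
\cyc[z_1\pm z_2]F(z_0)=0 .
\end{equation}
Second, the determinant formula of Frobenius \cite{Frob} reads
\begin{equation}\label{eq:Frob}
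\det\left(\frac{[W+\beta_j-\alpha_i]}{[W][\beta_j-\alpha_i]}\right)_{i,j=1}^n
=\frac{[W+\sum_i(\beta_i-\alpha_i)]}{[W]\prod_i[\beta_i-\alpha_i]}
\prod_{i<j}\frac{[\alpha_i-\alpha_j][\beta_i-\beta_j]}{[\alpha_i-\beta_j][\beta_i-\alpha_j]} .
\end{equation}

Let $\omega\in\hf\Omega$. Write $\omega\equiv\hf(j+\nu\varpi)$ modulo $\Omega$ with $j,\nu\in\{0,1\}$, and call $\vep=(-1)^j$ the {\em sign} and $\nu$ the {\em type} of $\omega$. Define
\[
\vt_\omega(z)=p^{1/8}e(-z/2)\,\theta(\vep e(z))\quad(\nu=0),\qquad
\vt_\omega(z)=\theta(\vep p^{1/2}e(z))\quad(\nu=1).
\]
Up to constants these are Jacobi's four theta functions; $\vt_0$ is odd and the others are even. For every representative $\omega$ we have
\begin{equation}\label{eq:vt}
\vt_\omega(z)=\mathrm{const}\cdot e(\eta_{2\omega}z/2)\,[z-\omega].
\end{equation}
The triple product identity gives
\begin{equation}\label{eq:E8}
\hf\sum_{\omega\in\frac12\Omega/\Omega}\ \prod_{i=0}^7\vt_\omega(x_i)
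=(p;p)^{-8}\sum_{\beta\in P}p^{\ipr\beta\beta/2}e(\ipr\beta x).
\end{equation}
Finally, the function
\[
B(z)=\frac{p^2\prod_{i=0}^7[x_i\pm z]}{[2z]^2[2z\pm\delta]}
\]
is even and elliptic. From $\theta(pu)=-u^{-1}\theta(u)$ one obtains, for each $\omega\in\hf\Omega$,
\begin{equation}\label{eq:B}
B(\omega+t)=\frac{\prod_{i=0}^7\vt_\omega(x_i\pm t)}{[2t]^2[2t\pm\delta]} .
\end{equation}

\section{\boldmath A $W(E_8)$-invariant series}\label{sec:2}

Until the end of Section \ref{sec:5} we assume that $n\delta\notin\Omega$ for all $n\ge1$. For $s=(\omega,\ell)\in(\hf\Omega/\Omega)\times\bZ_{>0}$, put $\xi_s^\pm=\omega\pm\ell\delta/2$ and
\begin{align}
m_s(x)&=\frac{1}{2\,[\delta]^2[2\delta]^2\cdots[\ell\delta]^2}
\prod_{i=0}^7\prod_{j=1}^{\ell}\vt_\omega\big(x_i+(j-\tfrac{\ell+1}2)\delta\big),\label{eq:m}\\
A_{ss'}&=\frac{[\xi_s^+-\xi_{s'}^+][\xi_s^--\xi_{s'}^-]}{[\xi_s^+-\xi_{s'}^-][\xi_s^--\xi_{s'}^+]} .\label{eq:A}
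\end{align}
The factor $A_{ss'}$ is symmetric and does not depend on the representatives of the half-periods, and $A_{ss}=0$. A finite set $S$ of such pairs is the same as a quadruple of strict partitions. Let $|S|$ be the sum of its $\ell$'s, and let $A_S$ be the product of $A_{ss'}$ over the two-element subsets of $S$. With $Q(x)=\ipr xx/2\delta$, we define
\begin{equation}\label{eq:tau}
Z_k(x)=\sum_{|S|=k}A_S\prod_{s\in S}m_s(x),\qquad
\tau(x)=\sum_{k\ge0}\Lambda^kZ_k(x)\,[Q(x)+c-k\delta].
\end{equation}
Thus $Z_0=1$, and $[\delta]^2Z_1$ is the theta function \eqref{eq:E8}. At $\Lambda=0$ we recover the canonical solution of \cite[Proposition 2.2]{Noumi}. Each $Z_k$ is visibly invariant under $W(D_8)$, the group of permutations and even sign changes of the $x_i$.

\begin{thm}\label{thm:formal}
Each $Z_k$ is $W(E_8)$-invariant. For every $c\in\bC$, the formal power series \eqref{eq:tau} in $\Lambda$ satisfies \eqref{eq:H} for all $C_3$-frames.
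\end{thm}

\begin{thm}\label{thm:conv}
Suppose that $\dist(n\delta,\Omega)\ge\gamma n^{-N}$ for all $n\ge1$, with some $\gamma,N>0$. Then there is $R=R(\varpi,\delta)>0$ such that \eqref{eq:tau} converges locally uniformly in $(x,\Lambda,c)$ on the set
\begin{equation}\label{eq:tube}
|\Lambda|\exp\Big(\frac{\pi}{\Im\varpi}\big(|\delta|^2\,|\Im(x/\delta)|^2-2\Im c\,\Im\delta\big)\Big)<R .
\end{equation}
For fixed $\Lambda$ and $c$, its sum is a holomorphic $W(E_8)$-invariant ORG $\tau$-function on this tube.
\end{thm}

The condition on $\delta$ holds almost everywhere, and the tubes exhaust $V$ as $\Lambda\to0$. Put $Z(\Lambda;x)=\sum_k\Lambda^kZ_k(x)$. Expanding the last factor of \eqref{eq:tau} gives, coefficientwise in $\Lambda$, the expected Fourier series
\[
\tau(x)=\frac1{(p;p)}\sum_{n\in\bZ}(-1)^np^{\binom n2}\,e\big((n-\hf)(Q(x)+c)\big)\,Z(\Lambda q^{\frac12-n};x).
\]

\section{Two families of Hirota equations}\label{sec:3}

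In this section $x$ is generic and $W=Q(x)+c$. Statements about series in $\Lambda$ refer to their coefficients, which are finite sums. For $s=(\omega,\ell)$, put $\kappa=e(\eta_{2\omega}\ell\delta/2)$ and, using \eqref{eq:vt},
\begin{equation}\label{eq:chi}
\chi_s(z)=\frac{\vt_\omega(z+\ell\delta/2)}{\vt_\omega(z-\ell\delta/2)}
=\kappa\,\frac{[z-\xi_s^-]}{[z-\xi_s^+]} .
\end{equation}
Then $\chi_s(-z)=1/\chi_s(z)$ and $m_s(x\pm v_i\delta)=m_s(x)\chi_s(\hf\delta\pm x_i)$; here the double sign denotes a choice. Define
\[
\Psi(z_1,\ldots,z_n)=\sum_S\Lambda^{|S|}A_S\,\big[W+z_1+\cdots+z_n-|S|\delta\big]
\prod_{s\in S}m_s(x)\chi_s(z_1)\cdots\chi_s(z_n).
\]
For distinct indices $i_1,\ldots,i_n$ and signs $\vep_j$ we have
\begin{equation}\label{eq:Miwa}
\tau\Big(x+\sum_j\vep_jv_{i_j}\delta\Big)=\Psi\big(\hf\delta+\vep_1x_{i_1},\ldots,\hf\delta+\vep_nx_{i_n}\big).
\end{equation}

\begin{lem}\label{lem:res}
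Let $\mathbf z=(z_1,\ldots,z_n)$ be generic, with $n\ge0$. As a function of $z$, $\Psi(z,\mathbf z)$ has the same multipliers as $[z+W+\sum z_j]$. Its poles are at most simple and lie at the points $\xi_s^+$ modulo $\Omega$. For every representative $\omega$,
\[
\Res_{z=\xi_s^+}\Psi(z,\mathbf z)=\kappa\,r_s\prod_j\chi_s(z_j)\cdot\Psi(\xi_s^-,\mathbf z),
\qquad r_s=\Lambda^\ell m_s(x)\frac{[\ell\delta]}{[0]'},
\]
where $[0]'$ is the derivative of $[z]$ at $0$.
\end{lem}

\begin{proof}
Under $z\mapsto z+\nu$, the function $\chi_s$ is multiplied by $e(\eta_\nu\ell\delta)$. These factors cancel the dependence on $|S|$ of the multiplier of the bracket. The points $\xi_s^+$ are distinct modulo $\Omega$, so only the sets $S=S'\sqcup\{s\}$ contribute to the residue. For these we use
\[
A_{ss'}\chi_{s'}(\xi_s^+)=\chi_{s'}(\xi_s^-),\qquad \xi_s^+-|S|\delta=\xi_s^--|S'|\delta .
\]
The restriction $s\notin S'$ can be dropped because $\chi_s(\xi_s^-)=0$.
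\end{proof}

\begin{prop}\label{prop:v}
The series $\tau$ satisfies \eqref{eq:H} for every frame $\{\pm v_i,\pm v_j,\pm v_k\}$.
\end{prop}

\begin{proof}
Consider the even function
\[
F(z)=\Psi(\hf\delta+z)\Psi(\hf\delta-z)-\Lambda^2B(z)\,\Psi(-\hf\delta+z)\Psi(-\hf\delta-z).
\]
It has the multipliers of $[z]^2$. Since $B(x_i)=0$, we have $F(x_i)=\tau(x\pm v_i\delta)$ by \eqref{eq:Miwa}. By \eqref{eq:three}, it suffices to show that $F$ is entire.

All possible poles have the form $\omega+t$ with $\omega\in\hf\Omega$ and $t\in\hf\bZ\delta$. Fix $\omega$ and put $\eta=\eta_{2\omega}$, $r_\ell=r_{(\omega,\ell)}$ and $\Phi(t)=e(-\eta t/2)\Psi(\omega+t)$. By Lemma \ref{lem:res},
\[
\Psi(-\omega+t)=C\,e(-\eta t/2)\Phi(t),\qquad \Res_{t=\ell\delta/2}\Phi(t)=r_\ell\,\Phi(-\ell\delta/2)\quad(\ell\ge1),
\]
with $C$ independent of $t$. Also, $\Phi$ is regular at $-\ell\delta/2$ for $\ell\ge0$. Hence $F(\omega+t)=Ce(\eta t)f(t)$, where
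\[
f(t)=\Phi(\hf\delta+t)\Phi(\hf\delta-t)-\Lambda^2B(\omega+t)\,\Phi(-\hf\delta+t)\Phi(-\hf\delta-t).
\]
This function is even, so we need only examine $t=(\ell-1)\delta/2$ with $\ell\ge1$. We use \eqref{eq:B} and \eqref{eq:m}.

For $\ell\ge3$ the pole is at most simple. Its residue is $\Phi(-\ell\delta/2)\Phi(\delta-\ell\delta/2)$ times
\[
r_\ell-\Lambda^2r_{\ell-2}\,\frac{\prod_i\vt_\omega(x_i\pm(\ell-1)\delta/2)}{[(\ell-1)\delta]^2[\ell\delta][(\ell-2)\delta]}=0 .
\]
For $\ell=2$ the second term has a simple pole coming from $B$. The residue is $\Phi(-\delta)\Phi(0)$ times
\[
r_2-\Lambda^2\,\frac{\prod_i\vt_\omega(x_i\pm\delta/2)}{2[0]'[\delta]^2[2\delta]}=0 .
\]
For $\ell=1$ the pole is at most double. The coefficient of $t^{-2}$ is $\Phi(-\delta/2)^2$ times
\[
-r_1^2+\Lambda^2\,\frac{\prod_i\vt_\omega(x_i)^2}{4([0]')^2[\delta]^2}=0,
\]
and there is no term in $t^{-1}$ because $f$ is even.
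\end{proof}

\begin{prop}\label{prop:s}
The series $\tau$ satisfies \eqref{eq:H} for every $C_3$-frame consisting of vectors $\hf(\pm v_0\pm v_1\pm v_2\pm v_3)$.
\end{prop}

\begin{proof}
For generic $z_0$ and $\mathbf z=(z_1,z_2,z_3)$, the function
\[
g(z)=\frac{[z-z_0]\,\Psi(z,z_0)\,\Psi(-z,\mathbf z)}{[z-z_1][z-z_2][z-z_3]}
\]
is elliptic. Its poles are at most simple and lie at $z_1,z_2,z_3$ and the $\xi_s^\pm$. Put
\[
M_s=\frac{[\xi_s^--z_0]\,\Psi(\xi_s^-,z_0)\,\Psi(-\xi_s^+,\mathbf z)}{[\xi_s^+-z_1][\xi_s^+-z_2][\xi_s^+-z_3]} .
\]
By Lemma \ref{lem:res} and \eqref{eq:chi}, the residue at $\xi_s^+$ is $\kappa^2r_sM_s$. At $\xi_s^-$ we apply the lemma with the representative $-\omega$, and find the residue $-\kappa^{-1}\kappa^3r_sM_s$. These cancel, so the residues at $z_1,z_2,z_3$ have sum zero. Since $\Psi(-z_1,\mathbf z)=\Psi(z_2,z_3)$, this says
\[
\sum_{{\rm cyc}(1,2,3)}[z_0-z_1][z_2-z_3]\,\Psi(z_0,z_1)\Psi(z_2,z_3)=0 .
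\]
Take $z_i=\hf\delta+x_i$. By \eqref{eq:Miwa} we obtain \eqref{eq:H}, centred at $x+\hf(v_0+v_1+v_2+v_3)\delta$, for the three vectors
\[
\hf(v_0+v_1-v_2-v_3),\quad \hf(v_0-v_1+v_2-v_3),\quad \hf(v_0-v_1-v_2+v_3).
\]
The other frames in the statement are images of this one under $W(D_8)$.
\end{proof}

\section{Proof of Theorem \ref{thm:formal}}\label{sec:4}

Let $L=\bZ^4\cup(\hf+\bZ)^4$ be the weight lattice of $D_4$. Its 24 unit vectors fall into three orthonormal bases with their negatives, and vectors from different bases are not orthogonal. Put $X(z)=e(z)+e(-z)$. For a unit vector $a\in L$ and $x\in\bC^4$, define $X_a=X(\ipr ax)$ and
\begin{align*}
D_aY&=Y(x+a\delta)+Y(x-a\delta),\\
E_aY&=X\big(\ipr ax-\tfrac k2\delta\big)Y(x+a\delta)+X\big(\ipr ax+\tfrac k2\delta\big)Y(x-a\delta).
\end{align*}

\begin{lem}\label{lem:rigid}
Let $\Im\delta>0$ and let $k\ge2$ be an integer. Let $Y=\sum_{\beta\in L}c(\beta)e(\ipr\beta x)$ be a $W(D_4)$-invariant finite sum. Suppose that
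\begin{equation}\label{eq:lin}
\cyc(X_{a_1}-X_{a_2})D_{a_0}Y=0,\qquad \cyc(X_{a_1}-X_{a_2})E_{a_0}Y=0
\end{equation}
for all orthonormal triples $a_0,a_1,a_2\in L$. Then $Y$ is constant.
\end{lem}

The proof is in Appendix \ref{sec:A}. Split the coordinates into the blocks $I_0=\{0,1,2,3\}$ and $I_1=\{4,5,6,7\}$, each with its own copy of $L$. Call a frame a {\em block frame} if it lies in one of these copies. By Propositions \ref{prop:v} and \ref{prop:s} and the $W(D_8)$-invariance, $\tau$ satisfies \eqref{eq:H} for all block frames.

Let $\sigma$ be the product of the reflections in the unit vectors $\hf\sum_{i\in I_0}v_i$ and $\hf\sum_{i\in I_1}v_i$. It is also the product of the reflections in their sum and their difference, which are roots. So $\sigma\in W(E_8)$. It preserves both copies of $L$ and of the $D_4$ root system. Therefore $\tau\circ\sigma$ also satisfies \eqref{eq:H} for all block frames.

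We prove $Z_k\circ\sigma=Z_k$ by induction on $k$. As $Z_k$ is meromorphic in $(\varpi,\delta)$, we may fix $\delta$ with $\Im\delta>0$ and take $p$ small. The case $k=0$ is trivial, and the case $k=1$ follows from \eqref{eq:E8}. For $k\ge2$, put $Y=Z_k-Z_k\circ\sigma$ and subtract the coefficients of $\Lambda^k$ in the equations for $\tau$ and $\tau\circ\sigma$. For every block frame this gives
\begin{equation}\label{eq:linell}
\begin{split}
\cyc[\ipr{a_1\pm a_2}x]\Big\{&\big[z\pm\big(\ipr{a_0}x-\tfrac k2\delta\big)\big]\,Y(x+a_0\delta)\\
&+\big[z\pm\big(\ipr{a_0}x+\tfrac k2\delta\big)\big]\,Y(x-a_0\delta)\Big\}=0 .
\end{split}
\end{equation}
Here $z=Q(x)+c+\hf(1-k)\delta$ is arbitrary, because $c$ is.

By \eqref{eq:m} and \eqref{eq:A} (see also \eqref{eq:Amult} below), $Y$ is a power series in $p^{1/2}$. Its coefficients are finite combinations of the $e(\ipr\beta x)$ with $\beta\in L\oplus L$, invariant under $W(D_4)\times W(D_4)$. None of them has a constant term, since $\sigma$ permutes the exponentials and fixes the constant one.

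Suppose that $Y\neq0$, and let $Y_0$ be its first nonzero coefficient. At $p=0$ we have $[z\pm z']=X(z)-X(z')$. So the lowest order of \eqref{eq:linell} shows that $Y_0$ satisfies \eqref{eq:lin} in each block. By Lemma \ref{lem:rigid}, $Y_0$ is independent of the variables of both blocks. It is thus a nonzero constant, which is a contradiction.

The element $\sigma$ sends the root $v_0+v_4$ to $v_0+v_4-\phi$, and $W(D_8)$ is transitive on the 128 roots with half-integer coordinates. Hence $W(D_8)$ and $\sigma$ generate a group containing all reflections of $W(E_8)$. So each $Z_k$ is $W(E_8)$-invariant, and so is $\tau$. As $W(E_8)$ is transitive on $C_3$-frames, Proposition \ref{prop:v} now gives all the equations \eqref{eq:H}. \qed

\section{Proof of Theorem \ref{thm:conv}}\label{sec:5}

Below, $C$ denotes constants depending only on $\varpi$ and $\delta$. Put $H(z)=\pi(\Im z)^2/\Im\varpi$. By quasi-periodicity,
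\[
C^{-1}\dist(z,\Omega)\le|[z]|e^{-H(z)}\le C,\qquad |\vt_\omega(z)|\le Ce^{H(z)} .
\]
Two integers $j\ne j'$ with $\dist(j\delta,\Omega)<t$ and $\dist(j'\delta,\Omega)<t$ differ by at least $(\gamma/2t)^{1/N}$. So at most $\ell(2t/\gamma)^{1/N}$ of the integers $1,\ldots,\ell$ satisfy $\dist(j\delta,\Omega)<t$. Integrating against $dt/t$ over $(0,1)$ gives
\[
\prod_{j=1}^\ell\min\{1,\dist(j\delta,\Omega)\}\ge C^{-\ell}.
\]
In $m_s(x)[\ell\delta]$, the values of $H$ at the arguments in the numerator add up to $\ell\sum_iH(x_i)+\tfrac23(\ell^3-\ell)H(\delta)$. Those in the denominator add up to $\tfrac13(2\ell^3+\ell)H(\delta)$. Hence
\[
|m_s(x)[\ell\delta]|\le C^\ell\exp\Big(\ell\sum_iH(x_i)\Big).
\]

Let $S$ have $n$ elements and $|S|=k\ge1$, so that $n^2\le8k$. Let $W=Q(x)+c\notin\Omega$. Apply \eqref{eq:Frob} with $\alpha_s=\xi_s^+$ and $\beta_s=\xi_s^-$. Each difference $\beta_{s'}-\alpha_s$ is at distance at least $\hf\gamma(2k)^{-N}$ from $\Omega$. So the $(s,s')$ entry of the matrix is bounded by
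\[
\frac{Ck^N}{\dist(W,\Omega)}\exp\Big(\frac{2\pi\Im W\,\Im(\beta_{s'}-\alpha_s)}{\Im\varpi}\Big).
\]
Along any permutation the differences $\beta_{s'}-\alpha_s$ add up to $-k\delta$. We have $n!(Ck^N)^n\le C^k$, and the number of sets $S$ with $|S|=k$ is at most $C^k$. Therefore
\[
\big|Z_k(x)[W-k\delta]\big|\le e^{O(\sqrt k)}\,C^k\exp\Big(\frac{\pi k}{\Im\varpi}\big(|\Im x|^2-2\Im W\Im\delta\big)\Big),
\]
locally uniformly for $W\notin\Omega$. A direct computation gives
\[
|\Im x|^2-2\Im Q(x)\Im\delta=|\delta|^2|\Im(x/\delta)|^2 .
\]
This proves convergence on \eqref{eq:tube} with $R=1/C$ away from $W\in\Omega$. The maximum principle in $c$ removes that restriction. The tube is stable under $W(E_8)$ and under translation by $\bR^8\delta$, so Theorem \ref{thm:formal} completes the proof. \qed

\section{A Fredholm determinant}\label{sec:6}

From now on we fix $\delta$ with $\Im\delta>0$, subject to no other condition. We replace the sums over $\ell$ in \eqref{eq:tau} by contour integrals. Put
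\begin{gather*}
a_*=\hf(v_4+v_5+v_6+v_7),\qquad y=x-a_*\varpi,\qquad t_i=e(y_i),\\
\lambda=\Lambda\,e(-\ipr{a_*}y),\qquad w=e(Q(x)+c).
\end{gather*}
To $s=(\omega,\ell)$, with $\omega$ of sign $\vep$ and type $\nu$, attach the point $(\nu,z_s)$ with $z_s=\vep q^{\ell/2}$. Put $\widetilde m_s=q^{\ell/2}\Lambda^\ell m_s(x)$. Then \eqref{eq:tau} becomes
\begin{equation}\label{eq:Tformal}
e\big(\hf(Q(x)+c)\big)\,\tau(x)=\sum_SA_S\;\theta\Big(w\prod_{s\in S}z_s^{-2}\Big)\prod_{s\in S}\widetilde m_s .
\end{equation}
The factor $A_{ss'}$ is the value at $(\nu,z_s)$, $(\nu',z_{s'})$ of the function
\begin{equation}\label{eq:Amult}
A=\frac{z'^2\,\theta(z/z')^2}{\theta(zz')^2}\quad(\nu=\nu'),\qquad
A=\frac{\theta(p^{1/2}z/z')^2}{\theta(p^{1/2}zz')^2}\quad(\nu\ne\nu').
\end{equation}

If $\omega'$ has the same sign as $\omega$ and the other type, then $\vt_\omega(z+\varpi/2)=\pm p^{-1/8}e(-z/2)\vt_{\omega'}(z)$. Hence
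\[
\widetilde m_s=\frac{\lambda^\ell q^{\ell/2}}{2[\delta]^2\cdots[\ell\delta]^2}
\prod_j\Big\{\prod_{i\in I_\nu}t_i^{-1/2}\theta(\vep q^jt_i)\prod_{i\notin I_\nu}\theta(\vep p^{1/2}q^jt_i)\Big\},
\]
where $j$ runs from $(1-\ell)/2$ to $(\ell-1)/2$ in unit steps. We claim that
\begin{equation}\label{eq:CG}
\widetilde m_s=\lambda^\ell\,C_{\nu,\vep,\ell}(y)\,G_\nu(z_s),
\end{equation}
where $C_{\nu,\vep,\ell}$ is entire in $y$, independent of $p$ and $\lambda$, and depends on $\ell$ only modulo 2, and
\[
G_\nu(z)=\frac{z^2(p;p)^2(qz^2;p,q)^2}{(p/z^2;p,q)^2}
\prod_{i\in I_\nu}\frac{(pq^{1/2}t_i^{\pm1}/z;p,q)}{(q^{1/2}t_i^{\pm1}z;p,q)}
\prod_{i\notin I_\nu}\frac{(p^{1/2}q^{1/2}t_i^{\pm1}/z;p,q)}{(p^{1/2}q^{1/2}t_i^{\pm1}z;p,q)} .
\]
Indeed, when the theta functions are written as products, the factors containing $p$ in $\widetilde m_s$ and in $G_\nu(z_s)$ agree. At $p=0$, the step $\ell\mapsto\ell+2$ multiplies both $\lambda^{-\ell}\widetilde m_s$ and $G_\nu(z_s)$ by
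\[
\frac{q^2\prod_{i\in I_\nu}(1-q^{1/2}t_iz_s)(1-q^{1/2}z_s/t_i)}{(1-qz_s^2)^2(1-q^2z_s^2)^2} .
\]
Finally, $1/G_\nu(z_s)$ is entire in $y$ at $p=0$. This proves \eqref{eq:CG}, and it defines $C_{\nu,\vep,\ell}$ by the cases $\ell=1,2$.

We now treat $\lambda,w,\varpi,y$ as independent variables, with
\[
\lambda\in\cG=\{\lambda\in\bC^*\mid\lambda^2\notin q^{\bZ}\},\qquad w\in\bC^* .
\]
Choose $0<r<1$ and an integer $\ell_0\ge0$ with $|q|^{(\ell_0+1)/2}<r<|q|^{\ell_0/2}$. Let $U_r$ be the set of $(\varpi,y)$ with $|p|<r^4$ and $r|q|^{1/2}|t_i|^{\pm1}<1$ for all $i$ and both signs. The union of the $U_r$ is
\[
U=\big\{(\varpi,y)\ \big|\ \Im\varpi>0,\ |\Im y_i|<\hf\Im\delta+\tfrac14\Im\varpi\ \ (0\le i\le7)\big\}.
\]
Define a complex measure $\mu$ on $\{0,1\}\times\bC^*$ as follows. It has an atom of mass $\widetilde m_s$ at $(\nu,z_s)$ for each $s$ with $\ell\le\ell_0$. On the circle $\{\nu\}\times\{|z|=r\}$ it is
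\begin{equation}\label{eq:mu}
G_\nu(z)\sum_{\vep=\pm1}\ \sum_{\ell=\ell_0+1}^{\ell_0+2}\lambda^\ell C_{\nu,\vep,\ell}(y)
\sum_{j\in\bZ}\frac{(\vep q^{\ell/2}/z)^j}{1-\lambda^2q^j}\ \frac{dz}{2\pi\sqrt{-1}\,z} .
\end{equation}
The sum over $j$ converges because $|q|^{\ell/2}<r<|q|^{\ell/2-1}$. Introduce the kernel
\[
K\big((\nu,z),(\nu',z')\big)=\frac{\theta(z^{-2})\,\theta(w\zeta)}{\theta(w)\,\theta(\zeta)},\qquad \zeta=\frac{p^{(\nu'-\nu)/2}}{zz'} .
\]
Let $T$ be $\theta(w)$ times the Fredholm determinant of $1+K$ with respect to $\mu$. By \eqref{eq:Frob},
\begin{equation}\label{eq:T}
T(\lambda,w;y)=\theta(w)\det(1+K)=\sum_{n\ge0}\frac1{n!}\int\theta\Big(w\prod_{i=1}^nz_i^{-2}\Big)\prod_{i<j}A_{ij}\ d\mu^{\otimes n},
\end{equation}
where $A_{ij}$ is the function \eqref{eq:Amult} of the $i$th and $j$th points.

\begin{thm}\label{thm:det}
Let $\Im\delta>0$.

$(1)$ The function $T$ does not depend on $r$, and it is holomorphic on $\cG\times\bC^*\times U$. It extends meromorphically to all $(\lambda,w,\varpi,y)$ with $\lambda\in\cG$, $w\in\bC^*$, $\Im\varpi>0$ and $y\in V$. For no $\varpi$ does it vanish identically.

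$(2)$ Let $\Im\varpi>0$, $\Lambda\in\bC^*$ and $c\in\bC$ be arbitrary, and put $\lambda(x)=\Lambda e(-\ipr{a_*}{x-a_*\varpi})$. Then
\[
\tau(x)=e\big(-\hf(Q(x)+c)\big)\,T\big(\lambda(x),\,e(Q(x)+c);\,x-a_*\varpi\big)
\]
is a meromorphic ORG $\tau$-function on $D_\Lambda=\{x\in V\mid\lambda(x)\in\cG\}$.
\end{thm}

The complement of $D_\Lambda$ is the union of the hyperplanes on which $x_4+x_5+x_6+x_7$ lies in one coset of the lattice $\bZ+\bZ\delta$. This coset moves with $\Lambda$. Since $\ipr{a_*}P\subset\hf\bZ$, the set $D_\Lambda$ is stable under $P\delta$.

\section{Proof of Theorem \ref{thm:det}}\label{sec:7}

\subsection{Convergence}

On $U_r$, any two points of the support of $\mu$ satisfy $|p|^{1/2}<|zz'|<1$, so $\theta(\zeta)\ne0$. The function $G_\nu$ has no pole on $|z|=r$. The masses of the atoms are holomorphic because $|q|^{\ell_0}>|p|$. Thus each term of \eqref{eq:T} is holomorphic on $\cG\times\bC^*\times U_r$.

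Where $\theta(w)\ne0$, the kernel and the total variation of $\mu$ are locally bounded. By Hadamard's inequality, the $n$th term is then $O(C^nn^{n/2}/n!)$ locally uniformly. By the maximum principle in $w$, the series converges locally uniformly on all of $\cG\times\bC^*\times U_r$.

Replacing $\lambda$ by $q\lambda$ multiplies $\mu$ by $z^2$, and $|z|<1$ on its support. Hence $T(q^n\lambda,w;y)\to\theta(w)$ as $n\to\infty$. So $T\not\equiv0$ for each $\varpi$.

\subsection{Comparison with the formal series}

\begin{lem}\label{lem:exp}
Fix $r$, a point $y$ allowed in $U_r$, $w\in\bC^*$ and $j\in\hf\bZ$. Then $T(\lambda,p^jw;y)$ is meromorphic in $h=p^{1/4}$ at $h=0$. Each of its Laurent coefficients extends holomorphically from $\cG$ to a neighbourhood of $\lambda=0$. Its Taylor series there is the coefficient of the same power of $h$ in the right-hand side of \eqref{eq:Tformal}, with $w$ replaced by $p^jw$.
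\end{lem}

\begin{proof}
The functions $G_\nu$ and $A$ are holomorphic at $h=0$. The theta function in \eqref{eq:T} has at most a pole there, of order bounded independently of $n$. Since \eqref{eq:T} converges uniformly on small circles $|h|=\mathrm{const}$, the first assertion follows, and the Laurent coefficients can be computed term by term.

Fix a power of $h$, and let $f(z_1,\ldots,z_n)$ be its coefficient in the product of the theta function, the $A_{ij}$, and the factors $G_\nu$ of those variables that lie on the circles. In each of these variables, $f$ is holomorphic on $0<|z_i|\le r$. It has a pole at $z_i=0$ of order at most some $N$ independent of $n$. Indeed, in $G_\nu$ and $A$ a power $z_i^{-d}$ occurs only together with at least $h^{2d}$. Also, only finitely many terms of the triple product series for $\theta(p^jw\prod z_i^{-2})$ contribute below a given order in $h$.

For a function $f(z)=\sum_{i\ge-N}f_iz^i$ of this kind, with $|\lambda|^2<|q|^N$ and $b=\vep q^{\ell/2}$, we have
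\[
\oint_{|z|=r}f(z)\sum_{i\in\bZ}\frac{(b/z)^i}{1-\lambda^2q^i}\,\frac{dz}{2\pi\sqrt{-1}\,z}
=\sum_{i\ge-N}\frac{f_ib^i}{1-\lambda^2q^i}=\sum_{m\ge0}\lambda^{2m}f(bq^m).
\]
By \eqref{eq:CG} and \eqref{eq:mu}, the circle integrals therefore supply exactly the missing atoms, those with $\ell>\ell_0$. So the chosen coefficient of the $n$th term of \eqref{eq:T} is holomorphic in the disc $|\lambda|^2<|q|^N$. It is $O(\lambda^n)$, and it equals the contribution to \eqref{eq:Tformal} of the sets $S$ with $n$ elements. The sum over $n$ converges uniformly on the circles $|\lambda|=\mathrm{const}$ contained in $\cG$. By the maximum principle it converges locally uniformly in the disc.
\end{proof}

The set $\cG$ is connected and the sets $U_r\cap U_{r'}$ are convex. So Lemma \ref{lem:exp} shows that $T$ is independent of $r$, and hence holomorphic on $\cG\times\bC^*\times U$.

For $v\in P$, and with $x=y+a_*\varpi$, put
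\[
T^v=T\big(\lambda q^{-\ipr{a_*}v},\ w\,e(\ipr vx)\,q^{\ipr vv/2};\ y+v\delta\big).
\]
This substitution preserves $\cG$, and it corresponds to $x\mapsto x+v\delta$ at fixed $\Lambda$ and $c$. The factor $e(-\hf(Q+c))$ contributes equally to the three terms of \eqref{eq:H}. So equation \eqref{eq:H}, centred at $x'=x-a_0\delta$, takes the form
\begin{equation}\label{eq:HT}
\begin{split}
[\ipr{a_1\pm a_2}{x'}]\,T\,T^{-2a_0}
&+[\ipr{a_2\pm a_0}{x'}]\,T^{a_1-a_0}T^{-a_1-a_0}\\
&+[\ipr{a_0\pm a_1}{x'}]\,T^{a_2-a_0}T^{-a_2-a_0}=0 .
\end{split}
\end{equation}
If $y$ is bounded and $p$ is small, all six values are defined by \eqref{eq:T} with a small $r$. The left-hand side is meromorphic at $h=0$. By Lemma \ref{lem:exp} and Theorem \ref{thm:formal}, each of its Laurent coefficients has zero Taylor series at $\lambda=0$, and so vanishes on $\cG$. Thus \eqref{eq:HT} holds for $y$ in any bounded set once $\Im\varpi$ is large enough.

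\subsection{Meromorphic continuation}

We first claim that there is $R_0$ such that every $b\in\bR^8$ with $|b|\ge R_0$ admits a $C_3$-frame with
\begin{equation}\label{eq:frame}
\ipr b{a_0}-|\ipr b{a_j}|\ge2\qquad(j=1,2).
\end{equation}
By homogeneity and compactness, it is enough to make the left-hand sides positive for each $b\ne0$. Choose $a_0$ maximizing $\ipr b{a_0}$ among all vectors that occur in frames. Using $W(E_8)$, assume $a_0=v_0$. If $|b_i|=|b_j|=b_0$ for distinct $i,j\ne0$, then some vector $\hf(v_0\pm v_i\pm v_j\pm v_k)$ would give at least $\tfrac32b_0$, contrary to the choice of $a_0$. So we can take for $a_1,a_2$ two vectors $v_i$ with $|b_i|<b_0$. This proves the claim.

Put $b=\Im y/\Im\delta$. Choose $C_0$ such that $U$ contains all points with $\Im\varpi>C_0$ and $|b|^2<R_0^2+1$. Suppose that $T$ has been continued meromorphically to $\Im\varpi>C_0$, $|b|^2<\rho$, where $\rho\ge R_0^2+1$. Let $\rho\le|b|^2<\rho+1$, and choose a frame as in \eqref{eq:frame}. The five points $b-2a_0$ and $b-a_0\pm a_j$ have squared length at most $|b|^2-2$. So we can solve \eqref{eq:HT} for $T$. The result is meromorphic for $y$ in a small ball and for all $\lambda\in\cG$, $w\in\bC^*$, $\Im\varpi>C_0$. It agrees with the function \eqref{eq:T} when $\Im\varpi$ is large. Hence it does not depend on the frame, and these local continuations glue. By induction, $T$ is meromorphic for $\Im\varpi>C_0$ and all $y\in V$.

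Thus $T$ is meromorphic on $\cG\times\bC^*\times U'$, where $U'=U\cup\{\Im\varpi>C_0\}$. The set $U'$ is a connected tube in the variables $(\varpi,y)$, and its convex hull is $\{\Im\varpi>0\}\times V$. We now use two classical theorems. Every meromorphic function on a domain in $\bC^n$ is a quotient of two holomorphic functions on that domain (Kajiwara--Sakai \cite{KS}). Every holomorphic function on a connected tube extends to its convex hull (Bochner, see \cite[Theorem 2.5.10]{Hor}); the extension is linear and continuous, so it preserves holomorphic dependence on parameters. Together they give the continuation asserted in (1). By the identity theorem, \eqref{eq:HT} holds everywhere.

Finally, fix $\varpi$, $\Lambda$ and $c$. The map
\[
x\mapsto\big(\lambda(x),\,e(Q(x)+c),\,\varpi,\,x-a_*\varpi\big)
\]
sends the connected set $D_\Lambda$ into the domain of $T$. Its image meets $\cG\times\bC^*\times U$, where $T$ is holomorphic, so it is not contained in the polar set. The pull-back of $T$ is therefore meromorphic, and \eqref{eq:HT} gives \eqref{eq:H}. \qed

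\section{Remarks on the constants of integration}\label{sec:8}

The gauge transformations $\tau\mapsto e(k\ipr xx+\ipr vx+c_0)\tau$ preserve \eqref{eq:H} \cite[Theorem 2.3]{Noumi}. Together with $\Lambda$ and $c$ they give twelve parameters.

\begin{prop}\label{prop:rank}
For generic $x$, the values on $x+P\delta$ of the twelve-parameter family obtained from Theorem \ref{thm:conv} have generic rank twelve in the parameters. For each $\delta$, the same holds for the family obtained from Theorem \ref{thm:det}, for all $\varpi$ outside a countable set.
\end{prop}

\begin{proof}
Put $b_1=v_0$ and $b_2=-v_0$. Choose $b_3,\ldots,b_{12}\in v_0+P$, not multiples of $v_0$, on which the ten functions $1$, $\ipr{v_i}b$, $\ipr bb$ are linearly independent. The points $x+b_j\delta$ lie in one orbit of $P\delta$. Put $W_j=Q(x+b_j\delta)+c$. Up to nonzero factors, the Jacobian at $\Lambda=0$ of the twelve values of \eqref{eq:tau} is the determinant with rows
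\[
\Big(1,\ b_j,\ \ipr{b_j}{b_j},\ \frac{[W_j]'}{[W_j]},\ Z_1(x+b_j\delta)\frac{[W_j-\delta]}{[W_j]}\Big).
\]
Take $x_0=0$ and $x_1,\ldots,x_7$ generic. Then $W_1=W_2$, while $W_j-W_1\notin\Omega$ for $j\ge3$. As a function of $c$, the determinant has a double pole at $W_1=0$. Its leading coefficient is a nonzero multiple of
\[
Z_1(x+v_0\delta)-Z_1(x-v_0\delta)=[\delta]^{-2}\vt_0(\delta)\prod_{i=1}^7\vt_0(x_i)\ne0 .
\]
This proves the first assertion.

The Jacobian for Theorem \ref{thm:det} is, up to a nonvanishing factor, meromorphic in $(\lambda,w,\varpi,y)$. By Lemma \ref{lem:exp}, its expansion in $h$ and $\lambda$ is that of the formal Jacobian, so it is not identically zero. It can therefore vanish identically for only countably many $\varpi$.
\end{proof}

A solution without zeros on a generic orbit $x+P\delta$ is a rational function of its values at twelve suitable points \cite{KMNOY06}. By Proposition \ref{prop:rank}, our solutions realize a nonempty open set of these initial values.

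Three questions are left open. First, we have not shown that every solution arises from Theorem \ref{thm:det} or as a limit of such solutions. In particular, we expect but do not prove that the hypergeometric $\tau$-function of \cite{Noumi} is such a limit. Second, we have not removed the hyperplanes excluded from $D_\Lambda$. Third, we expect $Z_k$ to agree, up to normalization, with the unrefined elliptic genus defined by residues in \cite{KKLPV}. This identification is neither proved nor used here.

\appendix
\section{Proof of Lemma \ref{lem:rigid}}\label{sec:A}

Put $u_i=e(x_i)$ and $d(t)=q^t+q^{-t}$. For real $t,t'$ we have $d(t)=d(t')$ only if $t=\pm t'$. Writing $X_i,D_i,E_i$ for $X_{v_i},D_{v_i},E_{v_i}$, we have
\[
D_iu^\beta=d(\beta_i)u^\beta,\qquad
E_iu^\beta=\big(d(\beta_i-\tfrac k2)u_i+d(\beta_i+\tfrac k2)u_i^{-1}\big)u^\beta .
\]
Denote by ${\rm D}(ijl)$ and ${\rm E}(ijl)$ the two equations \eqref{eq:lin} for the triple $v_i,v_j,v_l$. The hypotheses are invariant under triality. This group fixes $v_0+v_1$ and permutes the three linear forms
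\[
n_1=\beta_0-\beta_1,\qquad n_2=\beta_2-\beta_3,\qquad n_3=\beta_2+\beta_3 .
\]

Suppose that $Y$ is not constant. Let $M>0$ be the largest value of $\ipr\alpha\beta$, for $\alpha$ a root of $D_4$ and $c(\beta)\ne0$. Then
\begin{equation}\label{eq:out}
c(\beta)=0\quad\text{if }|\beta_i|+|\beta_j|>M\text{ for some }i\ne j .
\end{equation}
By $W(D_4)$-invariance, the set $F=\{\beta\mid c(\beta)\ne0,\ \beta_0+\beta_1=M\}$ is not empty. In each computation below, terms that vanish by \eqref{eq:out} are omitted.

\medskip\noindent{\em Step 1.}
Let $\beta\in F$. The coefficient of $u_0u^\beta$ in ${\rm D}(023)$ is $(d(\beta_3)-d(\beta_2))c(\beta)$. Hence $n_2n_3=0$. By triality, at most one of $n_1,n_2,n_3$ is nonzero at any point of $F$.

\medskip\noindent{\em Step 2.}
Choose $\beta\in F$ for which $\max_j|n_j|$ is largest. By triality and the reflection in $v_0-v_1$, we may assume $\beta=(\beta_0,\beta_1,0,0)$ with $\beta_0\ge\beta_1$. Then $c(\beta+v_0-v_1)=0$ by the choice of $\beta$. So the coefficient of $u_0u^\beta$ in ${\rm D}(012)$ is $(d(0)-d(\beta_1))c(\beta)$. It follows that $\beta=Mv_0$. The coefficient of $u_0u_1u^\beta$ in ${\rm E}(012)$ is
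\[
\big(d(M-\tfrac k2)-d(\tfrac k2)\big)c(\beta).
\]
Hence $M=k$ and $c(k,0,0,0)\ne0$.

\medskip\noindent{\em Step 3.}
The coefficient of $u_0^ku_2$ in ${\rm D}(012)$ and that of $u_0^ku_1u_2$ in ${\rm E}(013)$ give
\begin{align}
(d(1)-2)\,c(k-1,0,1,0)&=(d(k)-2)\,c(k,0,0,0),\label{eq:A1}\\
\big(d(\tfrac k2+1)-d(\tfrac k2-1)\big)(c_++c_-)&=\big(d(\tfrac k2)-d(\tfrac k2-1)\big)\,c(k-1,0,1,0),\label{eq:A2}
\end{align}
where $c_+=c(k-1,1,1,1)$ and $c_-=c(k-1,1,1,-1)$. These identities use only $M=k$. Since $k\ge2$, they imply $c_++c_-\ne0$.

Suppose $k\ge3$. The points $(k-1,1,1,\pm1)$ satisfy $\beta_0+\beta_1=M$, and two of the $n_j$ are nonzero at each of them. So $c_+=c_-=0$ by Step 1, which is a contradiction.

Suppose $k=2$. Then \eqref{eq:A1} and \eqref{eq:A2} reduce to
\[
c(2,0,0,0)=c(1,1,1,1)+c(1,1,1,-1).
\]
Triality permutes these three weights and preserves the condition $M=2$. So each of the three coefficients is the sum of the other two, and all three vanish. This contradicts Step 2. \qed

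\begin{thebibliography}{99}\small
\bibitem{BS} M.~Bershtein and A.~Shchechkin, $q$-deformed Painlev\'e $\tau$ function and $q$-deformed conformal blocks, J. Phys. A 50 (2017), 085202.
\bibitem{CGS} \c{S}.~\c{C}etin, I.~Gahramanov and D.~Sa\u{g}lam, An elliptic beta integral on $L(r,-1)\times S^1$ and its applications, arXiv:2612.10671.
\bibitem{DR} H.~Desiraju and P.~Roffelsen, A tau function for $q$-Painlev\'e VI as a Fredholm determinant, arXiv:2608.03345.
\bibitem{vD} J.~F.~van Diejen, Integrability of difference Calogero--Moser systems, J. Math. Phys. 35 (1994), 2983--3004.
\bibitem{Frob} G.~Frobenius, \"Uber die elliptischen Functionen zweiter Art, J. Reine Angew. Math. 93 (1882), 53--68.
\bibitem{GIL} O.~Gamayun, N.~Iorgov and O.~Lisovyy, Conformal field theory of Painlev\'e VI, JHEP 10 (2012), 038.
\bibitem{GL} P.~Gavrylenko and O.~Lisovyy, Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions, Comm. Math. Phys. 363 (2018), 1--58.
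\bibitem{Hor} L.~H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.
\bibitem{JM} M.~Jimbo and T.~Miwa, Solitons and infinite dimensional Lie algebras, Publ. RIMS 19 (1983), 943--1001.
\bibitem{JNS} M.~Jimbo, H.~Nagoya and H.~Sakai, CFT approach to the $q$-Painlev\'e VI equation, J. Integrable Syst. 2 (2017), xyx009.
\bibitem{KS} J.~Kajiwara and E.~Sakai, Generalization of Levi--Oka's theorem concerning meromorphic functions, Nagoya Math. J. 29 (1967), 75--84.
\bibitem{KMNOY03} K.~Kajiwara, T.~Masuda, M.~Noumi, Y.~Ohta and Y.~Yamada, ${}_{10}E_9$ solution to the elliptic Painlev\'e equation, J. Phys. A 36 (2003), L263--L272.
\bibitem{KMNOY06} K.~Kajiwara, T.~Masuda, M.~Noumi, Y.~Ohta and Y.~Yamada, Point configurations, Cremona transformations and the elliptic difference Painlev\'e equation, S\'emin. Congr. 14 (2006), 169--198.
\bibitem{KY} A.~P.~Kels and M.~Yamazaki, Lens generalisation of $\tau$-functions for the elliptic discrete Painlev\'e equation, arXiv:1810.12103.
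\bibitem{KKLPV} J.~Kim, S.~Kim, K.~Lee, J.~Park and C.~Vafa, Elliptic genus of E-strings, arXiv:1411.2324.
\bibitem{KW} M.~Kim and X.~Wang, Bootstrapping bilinear relations of discrete Painlev\'e systems from 5d gauge theories, arXiv:2608.15756.
\bibitem{NZ} S.~Nawata and R.-D.~Zhu, Instanton counting and O-vertex, arXiv:2107.03656.
\bibitem{Noumi} M.~Noumi, Remarks on $\tau$-functions for the difference Painlev\'e equations of type $E_8$, arXiv:1604.06869.
\bibitem{ORG} Y.~Ohta, A.~Ramani and B.~Grammaticos, An affine Weyl group approach to the eight-parameter discrete Painlev\'e equation, J. Phys. A 34 (2001), 10523--10532.
\bibitem{Rains05} E.~M.~Rains, Recurrences for elliptic hypergeometric integrals, Rokko Lectures in Math. 18 (2005), 183--199.
\bibitem{Rains18} E.~M.~Rains, Multivariate quadratic transformations and the interpolation kernel, SIGMA 14 (2018), 019.
\bibitem{Sakai} H.~Sakai, Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations, Comm. Math. Phys. 220 (2001), 165--229.
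\end{thebibliography}
\end{document}
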